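\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Def}{Definition}[section]

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\la}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bfu}{\boldsymbol{u}}

\begin{document}

\title{Almost every interval exchange transformation satisfies a prime number theorem}
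\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an irreducible permutation of $d\geq2$ letters and a probability vector $\la$, let $T_\la$ be the corresponding interval exchange transformation of $[0,1)$. We prove that, for some $c=c(d)>0$ and almost every $\la$,
\[
\#\{p\leq N:\ p\text{ prime},\ T_\la^px\in J\}=|J|\,\pi(N)+O_\la(N^{1-c})
\]
for all points $x$ and all intervals $J$. The primes can be replaced by any weight which is fixed in advance. We also prove that all prime orbits are equidistributed for the time-$s$ map of any uniquely ergodic translation flow, and of any primitive substitution tiling flow, for almost every $s$. Finally, we give a mixing system satisfying a prime number theorem, which solves a problem of Kanigowski.
\end{abstract}

\section*{Introduction}
In this paper, a map $T$ of a space $X$ with an invariant probability measure $\mu$ is said to satisfy a \emph{prime number theorem} (PNT) if
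\beq\label{pnt}
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\leq N}f(T^px)=\int_Xf\,d\mu
\eeq
for each bounded continuous $f$ and \textbf{each} $x\in X$. Here $p$ runs over the primes and $\pi(N)$ is the number of primes up to $N$.\footnote{Equivalently, one can use the averages $\frac1N\sum_{n\leq N}\Lambda(n)f(T^nx)$, where $\Lambda$ is the von Mangoldt function.} The averages in~\eqref{pnt} always converge for $\mu$-a.e.\ $x$ \cite{Bo1}, \cite{Wi}, so the difficulty lies in treating all orbits.

Sarnak's conjecture \cite{Sa} concerns the parallel problem for the M\"obius function. There, joinings are a powerful tool. For instance, Lema\'nczyk and M\"ullner \cite{Le-Mu} used them to show that primitive substitutions of constant length are orthogonal to all bounded, aperiodic, multiplicative functions. Joinings do not see a set of density zero, and the list of systems for which prime orbits are understood is much shorter. Besides rotations (Vinogradov), it includes nilsystems \cite{Gr-Ta}, automatic sequences \cite{Ma-Ri}, \cite{Mu}, the Zeckendorf sum of digits \cite{Dr-Mu-Sp}, analytic skew products \cite{Ka-Le-Ra} and some weakly mixing flows on the torus \cite{Ka}. For interval exchange transformations, the closest earlier result is due to Bourgain \cite{Bo2}, who proved a PNT for a special family of exchanges of three intervals. Other sparse averages are studied, by means of quantitative weak mixing, in \cite{Au}. To our knowledge, \eqref{pnt} has not been established for a typical interval exchange other than a rotation.

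We establish it for any number of intervals, with a power saving. Let $\A=\{1,\ldots,d\}$, $d\geq2$, and let $\Delta$ be the simplex of positive probability vectors in $\R^d$. Fix an irreducible\footnote{That is, no set $\{1,\ldots,k\}$ with $k<d$ is invariant.} permutation of $\A$. For $\la\in\Delta$, the map $T_\la$ cuts $[0,1)$ into half-open intervals of lengths $\la_1,\ldots,\la_d$ and rearranges them, by translations, according to this permutation.

\begin{Th}\label{t:main}
There is $c=c(d)>0$ with the following property. Let $\bfu:\N\to\C$ be any function. Then, for Lebesgue a.e.\ $\la\in\Delta$, there is $C>0$ such that
\beq\label{main}
\Big|\sum_{n\leq N}\bfu(n)\big(\one_J(T_\la^nx)-|J|\big)\Big|\leq CN^{\frac12-c}\Big(\sum_{n\leq 2N}|\bfu(n)|^2\Big)^{1/2}
\eeq
for all $N\geq1$, all $x\in[0,1)$ and all intervals $J=[y_1,y_2)\subset[0,1)$.
\end{Th}

The exceptional set of $\la$ has to depend on $\bfu$, since $\bfu$ may itself be read off an orbit of an interval exchange.

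\begin{Cor}\label{c:main}
For a.e.\ $\la\in\Delta$, the map $T_\la$ satisfies a PNT. More precisely,
\[
\sup_{x,\,J}\Big|\#\{p\leq N:\ T_\la^px\in J\}-|J|\,\pi(N)\Big|\ll_\la N^{1-c}.
\]
Moreover, let $A\subset\N$ be any set with $|A\cap[1,N]|/N^{1-c}\to\infty$. Then, for a.e.\ $\la$, the sequence $(T_\la^nx)_{n\in A}$ is equidistributed for every $x$.
\end{Cor}

For flows, we need no assumption on the system, provided that the time step is typical. By the \emph{tiling flow} of a primitive substitution (not necessarily of constant length), we mean a special flow over its subshift, under a positive roof function depending only on the zero coordinate.

\begin{Th}\label{t:flows}
Let $(\phi_t)$ be one of the following:

(i) the linear flow in any direction on any compact translation surface;

(ii) a tiling flow of any primitive substitution.

\noindent Then, for a.e.\ $s>0$ and every continuous $f$,
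\beq\label{comp}
\frac1N\sum_{n\leq N}\Lambda(n)f(\phi_{sn}x)-\frac1N\int_0^Nf(\phi_{st}x)\,dt\to0\quad\text{as }N\to\infty,
\eeq
\textbf{uniformly} in $x$.\footnote{In case (i), we consider only points whose forward orbit does not hit a singularity.} In particular, if the flow is uniquely ergodic, then $\phi_s$ satisfies a PNT for a.e.\ $s>0$.
\end{Th}

Unique ergodicity always holds in case (ii) \cite{Qu}, and it holds for a.e.\ direction in case (i) \cite{Ke-Ma-Sm}. Consider, for example, a billiard in a rational polygon, a typical direction and then a typical speed. Wherever the ball starts, its positions at prime times are equidistributed in the table, unless it hits a corner.

The systems above are not mixing. Kanigowski \cite{Ka} proved~\eqref{pnt} along a subsequence of $N$'s for some mixing flows, and asked for a mixing system satisfying a PNT (Problem~1.4 in \cite{Ka}). Our method provides one.

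\begin{Th}\label{t:mix}
There is a minimal, uniquely ergodic homeomorphism of a compact metric space which is mixing and satisfies a PNT.
\end{Th}

The proofs use no multiplicative structure. They rest on the fact that an orbit repeats long blocks, at distances which change with the parameter, and that a fixed weight cannot resonate with most of these distances. A qualitative form of this principle is Chaika's theorem \cite{Ch}: each ergodic automorphism is disjoint from a.e.\ interval exchange (see \cite{Ch-Hu} for flows). Theorem~\ref{t:main} can be viewed as a version of it which is strong enough to reach sets of density zero. The idea of combining the circle method with Riesz-type products comes from \cite{Bo2}. We also use Veech's way of producing rigidity times \cite{Ve}, and a drift function in the spirit of Eskin and Margulis \cite{Es-Ma}.

\section{Analytic necessities}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t\in\R$ to $\Z$. For functions on $\Z$ (with $\ell\in\N$) and on $\R$ (with $\ell>0$), respectively, set
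\begin{align*}
\widehat g(\xi)&=\sum_ng(n)e(-n\xi), & A_\ell g(n)&=\frac1\ell\sum_{0\leq j<\ell}g(n+j),\\
\widehat g(\xi)&=\int_\R g(t)e(-t\xi)\,dt, & A_\ell g(t)&=\frac1\ell\int_0^\ell g(t+r)\,dr.
\end{align*}
In both cases, the Fourier multiplier of $A_\ell$ has modulus at least $1/2$ for $|\xi|\leq1/(2\ell)$. Hence
\beq\label{low}
\int_{|\xi|\leq1/(2\ell)}|\widehat g(\xi)|^2\,d\xi\leq4\|A_\ell g\|_2^2.
\eeq
For $g\in L^2(\R)$ and $r\neq0$, the Cauchy--Schwarz inequality and a change of variable give
\beq\label{dil}
\int_1^2|g(r/s)|\,ds\leq2|r|^{-1/2}\|g\|_2.
\eeq

Two classical results will be needed for flows. The first is Ingham's theorem \cite{In}, which implies that
\beq\label{ingham}
\sum_{x-y\leq n\leq x}\Lambda(n)=(1+o(1))y\quad\text{as }x\to\infty,\text{ uniformly for }x^{2/3}\leq y\leq x.
\eeq
The second is van der Corput's estimate (\cite{Ti}, Theorem~5.9): if $F$ is real and $\kappa\leq|F''|\leq K\kappa$ on an interval $I$ with $|I|\geq1$, then
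\beq\label{vdc}
\sum_{j\in I\cap\Z}e(F(j))\ll_K|I|\kappa^{1/2}+\kappa^{-1/2}.
\eeq

\section{Basics on interval exchanges}
The permutation is fixed from now on. We denote by $\PP$ the normalized Lebesgue measure on $\Delta$, and by $\E$ the corresponding expectation. For vectors, $|\cdot|$ is the $\ell^1$-norm, and for matrices, $\|\cdot\|$ is the associated operator norm.

\subsection{Rauzy--Veech induction}
Everything we need from renormalization theory is contained in the following statement.

\begin{Prop}[\cite{Av-Go-Yo}, Sections 3 and 4]\label{p:agy}
There are $\kappa>0$, a matrix $B_*\in SL_d(\Z)$ with positive entries, and a countable set $\mathcal B$ of matrices of the form $B'B_*$, with $B'\in SL_d(\Z)$ non-negative, such that:

(i) The simplices $\Delta_B=\Delta\cap B\R_{>0}^d$, $B\in\mathcal B$, partition $\Delta$ up to a null set.

(ii) For $\la\in\Delta_B$, the first return map of $T_\la$ to $[0,|B^{-1}\la|)$ is the interval exchange with the same permutation and with lengths $B^{-1}\la$. Until it returns, its $b$-th interval is moved by translations, and it lies exactly $B_{ab}$ times in the $a$-th interval of $T_\la$.

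(iii) $\sum_{B\in\mathcal B}\PP(\Delta_B)\|B\|^\kappa<\infty$.\footnote{One fixes a neat, strongly positive loop at our permutation in the Rauzy diagram, and runs the induction until this loop has been completed for the first time. Property (iii) is the exponential tail estimate, Theorem~4.7 in \cite{Av-Go-Yo}; see also \cite{Bu}. The return map in \cite{Av-Go-Yo} is taken at the beginning of the loop, and is conjugate to ours by $B_*$.}
\end{Prop}

By iterating, we associate to a.e.\ $\la$ a sequence $B_1,B_2,\ldots\in\mathcal B$. Let $\cf_n$ be the $\sigma$-algebra generated by $B_1,\ldots,B_n$, and set
\[
\la^{(n)}=(B_1\cdots B_n)^{-1}\la,\quad h^{(n)}=(B_1\cdots B_n)^{\top}(1,\ldots,1)^{\top},\quad H_n=\min_ah^{(n)}_a.
\]
Let $D$ be the largest entry of $B_*$. Each $B_n$ has positive entries and ends with the factor $B_*$, so
\beq\label{heights}
h_a^{(n)}\leq DH_n,\quad h^{(n)}_a\leq H_{n+1},\quad H_{n+1}\geq2H_n,\quad|\la^{(n+1)}|\leq\tfrac12|\la^{(n)}|.
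\eeq
The projective map $\nu\mapsto B_1\cdots B_n\nu/|B_1\cdots B_n\nu|$ of $\Delta$ has Jacobian $\langle h^{(n)},\nu\rangle^{-d}$. Therefore:
\beq\label{dist}
\text{given $\cf_n$, the vector $\la^{(n)}/|\la^{(n)}|$ has $\PP$-density between $D^{-d}$ and $D^d$.}
\eeq
Together with (iii), this yields a constant $C_0$ such that
\beq\label{moment}
\E\big(\|B_{n+1}\cdots B_{n+j}\|^\kappa\,\big|\,\cf_n\big)\leq C_0^j\quad\text{for all }n,j\geq0.
\eeq
By Markov's inequality and the Borel--Cantelli lemma, there is $C_1\geq1$ such that, for a.e.\ $\la$,
\beq\label{growth}
|h^{(n)}|\leq e^{C_1n}\quad\text{for all large }n.
\eeq

\subsection{Towers and blocks}
Write $T=T_\la$, and let $I_a^{(n)}$, $a\in\A$, be the intervals of the $n$-th induced map. The intervals $T^jI_a^{(n)}$, $0\leq j<h_a^{(n)}$, $a\in\A$, partition $[0,1)$. We call them the \emph{floors of level} $n$. Each floor has length at most $1/H_n$, and two visits of an orbit to the same floor are at least $H_n$ apart.

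For every $x$, the passages of $(T^jx)_{j\in\Z}$ through the $d$ towers cut $\Z$ into intervals, which we call \emph{$n$-blocks}. An $n$-block carries a letter $a\in\A$ and has length $h_a^{(n)}$. An $(n+1)$-block with letter $b$ is a union of $n$-blocks, whose letters spell a word depending only on $b$. This defines a substitution with incidence matrix $B_{n+1}$. If $f$ is constant on the floors of some level $\leq n$, then the word read by $j\mapsto f(T^jx)$ on an $n$-block depends only on the letter of the block.

\begin{Lemma}\label{l:contr}
Set $\varrho=1-1/(dD)$. If $f:[0,1)\to[0,1]$ is constant on the floors of level $n$, then its average over any $(n+j)$-block differs from $\int f$ by at most $\varrho^j$.
\end{Lemma}
\begin{proof}
At each level $\geq n$ there are $d$ block averages, and $\int f$ is a convex combination of them. When we pass to the next level, the vector of block sums and the vector of block lengths are both multiplied first by $(B')^{\top}$ and then by $B_*^{\top}$. Each of these operations replaces the $d$ ratios by convex combinations of them. In the second one, the index with the largest length has weight at least $1/(dD)$ in every combination. So the diameter of the set of ratios is multiplied by at most $\varrho$.
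\end{proof}

The next lemma is a weak form of Zorich's theorem \cite{Zo}.

\begin{Lemma}\label{l:disc}
There is $c_1>0$ such that, for a.e.\ $\la$ and all $x,y\in[0,1)$, $\ell\geq1$,
\[
\Big|\frac1\ell\sum_{0\leq j<\ell}\one_{[0,y)}(T^jx)-y\Big|\ll_\la\ell^{-c_1}.
\]
\end{Lemma}
\begin{proof}
Let $\ell$ be large and $n=\lfloor\log\ell/(4C_1)\rfloor$. Replacing $y$ by the left endpoint of its floor of level $n$ changes the expression by $O(2^{-n}+1/\ell)$. By~\eqref{growth}, the $2n$-blocks contained in $[0,\ell)$ cover all but $2\sqrt\ell$ of its points. Lemma~\ref{l:contr} now gives the bound $O(\varrho^n+\ell^{-1/2})$.
\end{proof}

\subsection{Strategy of the proof}
Let $g(n)=f(T^nx)\one_{[1,N]}(n)$ and $U(\xi)=\sum_{n\leq N}\bfu(n)e(n\xi)$. For any nowhere vanishing $Q$,
\[
\Big|\sum_n\bfu(n)g(n)\Big|^2=\Big|\int_0^1U\widehat g\Big|^2\leq\int_0^1|Q|^2|\widehat g|^2\cdot\int_0^1\frac{|U|^2}{|Q|^2}.
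\]
We will build a trigonometric polynomial $Q$ which depends on $\la$ but \textbf{not} on $x$. The first factor on the right will be $O(N)$ for every orbit, just as for $Q=1$. On the other hand, for each fixed $\xi$ away from zero, $\E|Q(\xi)|^{-2}$ will be polynomially small. This bounds the second factor whatever $U$ is. The frequencies near zero are handled by Lemma~\ref{l:disc}.

\section{Rigid steps and the weight $Q$}
\subsection{Heights modulo one}
Set $\gamma=\min(1/2,\kappa/d)$ and, for $\xi\in\R\setminus\Z$,
\[
V_n=V_n(\xi)=\Big(\max_a\|h_a^{(n)}\xi\|\Big)^{-\gamma}.
\]
This is finite, because our matrices are automorphisms of $\R^d/\Z^d$. Also, $V_n\geq1$ and $V_0=\|\xi\|^{-\gamma}$. The walk $\xi h^{(n)}$ on the torus is the basic object in the study of weak mixing \cite{Ve}, \cite{Av-Fo}, \cite{Av-Fo-Sa}. We need it only for one $\xi$ at a time, which is much easier.

\begin{Lemma}\label{l:drift}
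There are $m_0\in\N$ and $C_2\geq1$, independent of $\xi$, such that for all $n\geq0$ and all positive multiples $m$ of $m_0$,
\[
\E(V_{n+m}\,|\,\cf_n)\leq\tfrac18V_n+C_2.
\]
\end{Lemma}
\begin{proof}
Let $z\in[-\frac12,\frac12]^d$ represent $\xi h^{(n)}$ modulo $\Z^d$, so that $V_n=|z|_\infty^{-\gamma}$. Put $M=B_{n+1}\cdots B_{n+m_0}$ and $\nu=\la^{(n)}/|\la^{(n)}|$. Then $M^{\top}z$ represents $\xi h^{(n+m_0)}$. By~\eqref{heights},
\[
|\langle z,\nu\rangle|=|\langle M^{\top}z,M^{-1}\nu\rangle|\leq2^{-m_0}|M^{\top}z|_\infty.
\]
Thus, if $|M^{\top}z|_\infty\leq1/2$, then $V_{n+m_0}\leq2^{-\gamma m_0}|\langle z,\nu\rangle|^{-\gamma}$.

Otherwise, $|z|_\infty\gg\|M\|^{-1}$. The inverse of $M^{\top}$ is an integer matrix of norm $O(\|M\|^{d-1})$, whence
\[
|z|_\infty=\mathrm{dist}_\infty(z,\Z^d)\ll\|M\|^{d-1}\mathrm{dist}_\infty(M^{\top}z,\Z^d).
\]
In this case, $V_{n+m_0}\ll\|M\|^{d\gamma}\leq\|M\|^\kappa$.

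The supremum of $|\langle z,\cdot\rangle|$ on $\Delta$ equals $|z|_\infty$. As $\langle z,\cdot\rangle$ is affine, the set where $|\langle z,\cdot\rangle|\leq t|z|_\infty$ has measure $O_d(t)$. Since $\gamma\leq1/2$, it follows from~\eqref{dist} that $\E(|\langle z,\nu\rangle|^{-\gamma}\,|\,\cf_n)\ll V_n$. Using~\eqref{moment} as well, we get
\[
\E(V_{n+m_0}\,|\,\cf_n)\leq C\,2^{-\gamma m_0}V_n+C\,C_0^{m_0},
\]
where $C$ depends only on $d$ and $D$. Choose $m_0$ with $C2^{-\gamma m_0}\leq1/8$ and iterate.
\end{proof}

\subsection{Rigid steps}
We now fix the constants
\begin{gather*}
C_3=216D^2,\qquad\tau=(16C_2)^{-1/\gamma},\qquad\vep=\frac{\tau^2}{32\,dD^{2d}C_2C_3},\\
\beta=\frac{\vep^{d-1}}{2D^d},\qquad\theta=\frac{\beta}{16C_2},
\end{gather*}
and then a multiple $m$ of $m_0$ so large that $\varrho^m<\vep$ and $(\vep-\varrho^m)^{d-1}\geq\vep^{d-1}/2$.

\begin{Def}
Step $i\geq0$ is \emph{rigid of type} $a\in\A$ if, in each column of the matrix $B_{im+1}\cdots B_{(i+1)m}$, the entry in row $a$ is at least $1-\vep$ times the sum of the column. We then put $q_i=h_a^{(im)}$.
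\end{Def}

In other words, inside each $(i+1)m$-block, all but a proportion $\vep$ of the $im$-blocks carry the letter $a$. This event belongs to $\cf_{(i+1)m}$, and a step has at most one type.

Let $\nu=\la^{(im)}/|\la^{(im)}|$. If step $i$ has type $a$, then $\nu_a\geq1-\vep$. Conversely, if $\nu_a\geq1-\vep+\varrho^m$, then step $i$ has type $a$, by Lemma~\ref{l:contr} applied to $T_\nu$ and to the indicator of its $a$-th interval. Since $\PP(\la_a\geq1-t)=t^{d-1}$, we deduce from~\eqref{dist} that
\beq\label{prob}
\beta\leq\PP(\text{step $i$ has type $a$}\,|\,\cf_{im})\leq2D^{2d}\beta\quad\text{for each }a\in\A.
\eeq

If step $i$ is rigid, set
\[
P_i(\xi)=\frac{\tau+1-e(q_i\xi)}{\sqrt{\tau^2+C_3\vep}}.
\]
If it is not, set $P_i=1$ and $q_i=0$. Our weight is
\[
Q_k=\prod_{k\leq i<2k}P_i.
\]

\subsection{The weight along an arbitrary orbit}
\begin{Prop}\label{p:orbit}
Assume that $4(3/\tau)^{2k}H_{2km}\leq N$. Let $f$ be constant on the floors of level $km$, with $|f|\leq1$. For $x\in[0,1)$ and $X\leq N$, put $g(n)=f(T^nx)\one_{[1,X]}(n)$. Then
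\[
\int_0^1|Q_k(\xi)|^2|\widehat g(\xi)|^2\,d\xi\leq2N.
\]
\end{Prop}
\begin{proof}
We first ignore the truncation. Let $g_k(n)=f(T^nx)$, $n\in\Z$. For $i\geq k$, let $g_{i+1}=g_i$ if step $i$ is not rigid, and
\[
g_{i+1}(n)=\frac{(\tau+1)g_i(n)-g_i(n+q_i)}{\sqrt{\tau^2+C_3\vep}}
\]
if it is. Let $E_i$ be the supremum of the averages of $|g_i|^2$ over intervals of $\Z$ of length at least $H_{im}$. Then $E_k\leq1$. We claim that $E_{i+1}\leq E_i$.

This is clear for a non-rigid step, so assume that step $i$ has type $a$. By~\eqref{heights},
\beq\label{degree}
\sum_{j<i}q_j\leq\sum_{j<i}H_{(j+1)m}\leq2H_{im}.
\eeq
Hence $g_i(n)$ is a fixed linear combination of $g_k(n),\ldots,g_k(n+2H_{im})$. Call an $im$-block \emph{good} if it and the next three $im$-blocks all carry the letter $a$. On the union of these four blocks, $g_k$ has period $q_i\geq H_{im}$. Thus $g_i(n+q_i)=g_i(n)$ for $n$ in a good block, and there the numerator of $g_{i+1}(n)$ equals $\tau g_i(n)$.

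Let $I\subset\Z$ be an interval with $|I|\geq H_{(i+1)m}$. Let $I'$ be the union of the $(i+1)m$-blocks meeting $I$ and of the next three such blocks. By~\eqref{heights}, $|I'|\leq6D|I|$. So at most $6D\vep|I|/H_{im}$ of the $im$-blocks in $I'$ carry a letter other than $a$, and at most $24D\vep|I|/H_{im}$ of the $im$-blocks meeting $I$ are not good. Each of them has length between $H_{im}$ and $DH_{im}$. By the triangle inequality in $\ell^2$, the squared numerator of $g_{i+1}$ sums to at most $9DH_{im}E_i$ on such a block. Altogether,
\[
(\tau^2+C_3\vep)\sum_{n\in I}|g_{i+1}(n)|^2\leq\tau^2E_i|I|+216D^2\vep E_i|I|,
\]
which proves the claim. As $N\geq H_{2km}$, we get $\sum_{n=1}^N|g_{2k}(n)|^2\leq N$.

Now apply the same operations to $g$ instead of $g_k$. The resulting sequence $\widetilde g$ has Fourier transform $Q_k\widehat g$ and is bounded by $(3/\tau)^k$. Put $r=2H_{2km}$. By~\eqref{degree}, $\widetilde g(n)=g_{2k}(n)$ for $1\leq n\leq X-r$, and $\widetilde g(n)=0$ for $n\leq-r$ and for $n>X$. Hence $\|\widetilde g\|_2^2\leq N+2r(3/\tau)^{2k}\leq2N$, and Parseval's identity ends the proof.
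\end{proof}

\subsection{The weight at a fixed frequency}
\begin{Prop}\label{p:freq}
For all $\xi\in\R\setminus\Z$ and $k\geq1$,
\[
\E|Q_k(\xi)|^{-2}\leq3C_2(1-\theta)^k\|\xi\|^{-\gamma}.
\]
\end{Prop}
\begin{proof}
Put $Y_i=|P_i(\xi)|^{-2}$. The real part of $1-e(t)$ is non-negative, so
\[
|\tau+1-e(t)|\geq\max(\tau,4\|t\|).
\]
Thus $Y_i=1$ for a non-rigid step, while for a rigid one
\[
Y_i\leq1+\frac{C_3\vep}{\tau^2}=1+\frac1{32\,dD^{2d}C_2}\leq2.
\]
If $V_{im}\leq16C_2$, then $\|h_a^{(im)}\xi\|\geq\tau$ for some $a$ determined by $\cf_{im}$. When step $i$ has this type, $Y_i\leq2\tau^2/(16\tau^2)<1/2$. Therefore, by~\eqref{prob} and since $\beta=16C_2\theta$,
\[
\E(Y_i\,|\,\cf_{im})\leq1+\theta-8C_2\theta\,\one_{\{V_{im}\leq16C_2\}}.
\]
Set $W_i=1+\theta V_{im}$. Using $Y_i\leq2$ and Lemma~\ref{l:drift}, we obtain
\begin{align*}
\E(Y_iW_{i+1}\,|\,\cf_{im})&\leq\E(Y_i\,|\,\cf_{im})+2\theta\big(\tfrac18V_{im}+C_2\big)\\
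&\leq1+\tfrac14\theta V_{im}+3C_2\theta-8C_2\theta\,\one_{\{V_{im}\leq16C_2\}}.
\end{align*}
The last expression is at most $1-\theta+\frac12\theta V_{im}$. This is clear if $V_{im}\leq16C_2$, and otherwise it follows from $3C_2+1\leq V_{im}/4$. As $\theta\leq1/2$, we have shown that
\[
\E(Y_iW_{i+1}\,|\,\cf_{im})\leq(1-\theta)W_i.
\]
Since $Y_j$ is $\cf_{im}$-measurable for $j<i$, it follows that
\[
\E\prod_{k\leq i<2k}Y_i\leq\E\Big(W_{2k}\prod_{k\leq i<2k}Y_i\Big)\leq(1-\theta)^k\,\E W_k.
\]
Finally, $\E W_k\leq1+V_0+C_2\leq3C_2V_0$ by Lemma~\ref{l:drift}.
\end{proof}

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:main}}
{\em Proof of Theorem~\ref{t:main}}: Let $N$ run over large powers of $2$. Put
\[
\eta=\frac1{4C_1m+4\log(3/\tau)},\qquad k=\lfloor\eta\log N\rfloor,\qquad\ell=\lfloor N^{\theta\eta/2}\rfloor,
\]
and $U(\xi)=\sum_{n\leq N}\bfu(n)e(n\xi)$. Consider the function of $\la$
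\[
Z_N=\int_{1/(2\ell)\leq|\xi|\leq1/2}\frac{|U(\xi)|^2}{|Q_k(\xi)|^2}\,d\xi.
\]
By Proposition~\ref{p:freq}, $\E Z_N\ll N^{-\theta\eta}\ell\,\|U\|_2^2\leq N^{-\theta\eta/2}\|U\|_2^2$. Markov's inequality and the Borel--Cantelli lemma show that, for a.e.\ $\la$,
\beq\label{ZN}
Z_N\leq N^{-\theta\eta/4}\|U\|_2^2\quad\text{for all large }N.
\eeq
Fix $\la$ for which~\eqref{growth}, \eqref{ZN} and Lemma~\ref{l:disc} hold. For large $N$, our choice of $\eta$ gives $(3/\tau)^{2k}H_{2km}\leq\sqrt N$, so Proposition~\ref{p:orbit} applies.

Take any $x,y\in[0,1)$ and $X\leq N$. Let $y'$ be the left endpoint of the floor of level $km$ containing $y$, and set
\[
g(n)=(\one_{[0,y)}(T^nx)-y)\one_{[1,X]}(n),\qquad g^*(n)=(\one_{[0,y')}(T^nx)-y)\one_{[1,X]}(n).
\]
Then $\|g-g^*\|_2^2\leq1+N2^{-k}$. By Lemma~\ref{l:disc}, $\|A_\ell g\|_2^2\ll_\la N\ell^{-2c_1}+\ell$.

We split the integral $\sum_n\bfu(n)g(n)=\int_{-1/2}^{1/2}U\widehat g$ at $|\xi|=1/(2\ell)$. On the inner part, we use~\eqref{low}. On the outer part, we replace $g$ by $g^*$ and insert the weight $Q_k$. The Cauchy--Schwarz inequality gives
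\[
\Big|\sum_n\bfu(n)g(n)\Big|\leq2\|U\|_2\|A_\ell g\|_2+\|U\|_2\|g-g^*\|_2+(2NZ_N)^{1/2}.
\]
Each of the three terms is $O_\la(N^{\frac12-c}\|U\|_2)$, where $c>0$ depends only on the permutation. There are finitely many permutations of $\A$, so we can take $c=c(d)$.

Given a large $X$, choose $N$ with $X\leq N<2X$. We obtain~\eqref{main}, with $X$ in place of $N$, for $J=[0,y)$, and hence for all $J$. For bounded $X$, \eqref{main} follows from the Cauchy--Schwarz inequality. \qed

\medskip\noindent
{\em Proof of Corollary~\ref{c:main}}: Let $\bfu$ be the indicator of the primes, or of $A$. The right hand side of~\eqref{main} is then $O(N^{1-c})$. \qed

\section{Flows of small rank}
A general translation flow or substitution need not have rigid steps. We will now use only the fact that there are few long blocks, and let the time step supply the randomness.

\begin{Def}\label{d:rank}
Let $\cg$ be a uniformly bounded family of measurable functions on $[0,\infty)$. We say that $\cg$ has \emph{small rank} if there is $C$ with the following property. For all $L\geq1$ and $0<\delta<1$, there are at most $C\delta^{-1}\log^C(3L/\delta)$ measurable functions $w$ on $[0,CL]$, bounded by $C$, such that for each $g\in\cg$ and each interval $I\subset[0,\infty)$ of length $L$, one of them satisfies
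\[
|g(t)-w(t-y)|\leq\delta\quad\text{for all }t\in I,
\]
for some $y$ with $I-y\subset[0,CL]$. We call these functions \emph{$(L,\delta)$-models}.
\end{Def}

\subsection{A maximal estimate}
In this subsection, $\lesssim$ denotes an inequality up to a factor $C\log^CN$, where $C$ depends only on $\cg$.

\begin{Prop}\label{p:max}
Let $\cg$ have small rank, let $N\geq3$ and $\ell=N^{3/4}$. For $v\in L^2(\R)$, set
\[
\Phi_v(s)=\sup_{g\in\cg}\ \sup_{0\leq X\leq N}\Big|\int_0^Xv(t)\,(g-A_\ell g)(st)\,dt\Big|.
\]
Then\footnote{As a supremum of continuous functions, $\Phi_v$ is measurable. We have not tried to optimize the exponent.}
\[
\int_1^2\Phi_v(s)\,ds\lesssim N^{\frac12-\frac1{1008}}\|v\|_2.
\]
\end{Prop}
\begin{proof}
Write $b=g-A_\ell g$. For $L\geq\ell$, the family of all such $b$ has $(L,\delta)$-models as in Definition~\ref{d:rank}, with a constant independent of $\ell$. Indeed, take $w-A_\ell w$, where $w$ is a $(2L,\delta/2)$-model for $\cg$, extended by zero. Below, models always refer to the family of the $b$'s.

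Assume that $\|v\|_2=1$ and put $\delta=N^{-1/1008}$. Write $v=v_1+v_2$, where $\widehat{v_1}$ is the restriction of $\widehat v$ to the set on which $|\widehat v|>\delta^{20}\sqrt N$. Then
\beq\label{split}
\|\widehat{v_1}\|_1\leq\delta^{-20}N^{-1/2},\qquad\|\widehat{v_2}\|_\infty\leq\delta^{20}N^{1/2},\qquad\|v_2\|_2\leq1.
\eeq
We show that $\int_1^2\Phi_{v_i}\lesssim\delta\sqrt N$ for $i=1,2$.

\smallskip
\emph{The function $v_1$.} Let $\Psi_\xi(s)$ be the supremum of $|\int_0^Yb(t)e(\xi t/s)\,dt|$ over all $b$ and all $Y\leq2N$. By Fourier inversion and~\eqref{split}, it is enough to prove that
\beq\label{pure}
\int_1^2\Psi_\xi(s)\,ds\lesssim\delta^{21}N=N^{47/48}\quad\text{for every }\xi\in\R.
\eeq
A shift of the variable in $A_\ell g$ gives $\Psi_\xi(s)\ll\ell+N\ell|\xi|$. This settles the case $|\xi|\leq N^{-7/8}$.

For larger $|\xi|$, put $\delta_1=N^{-1/48}$ and take the $(2N,\delta_1)$-models $w$. Divide their domain into $O(1/\delta_1)$ intervals $I$ of length at most $\delta_1N$. A translation changes a Fourier transform only by a factor of modulus one, so
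\[
\Psi_\xi(s)\ll\delta_1N+\sum_w\sum_I|\widehat{w\one_I}(-\xi/s)|.
\]
By~\eqref{dil} and Plancherel's theorem, the integral of this over $[1,2]$ is $\lesssim\delta_1N+\delta_1^{-2}N^{7/16}N^{1/2}=2N^{47/48}$. This proves~\eqref{pure}.

\smallskip
\emph{The function $v_2$.} Put $H=\delta^4N\geq\ell$ and $I_j=[jH,(j+1)H]$. For each $(2N,\delta)$-model $W$, we make the following choice once and for all. Call $j$ \emph{admissible} if $I_j$ lies in the domain of $W$, and there are an $(H,\delta)$-model $w_j$ and a number $y_j$ such that $w_j(t-y_j)$ is defined and within $2\delta$ of $W(t)$ for all $t\in I_j$. Fix such $w_j$ and $y_j$. Note that $y_j=jH+O(H)$.

Let $\mathcal R$ be the list, with multiplicities, of all differences $y_{j'}-y_j$ of modulus at least $H$, taken over all $W$. It has $\lesssim\delta^{-1}\delta^{-8}=\delta^{-9}$ terms. Define
\[
M(r)=\sup_I\Big|\int_Iv_2(t)\overline{v_2(t+r)}\,dt\Big|,
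\]
where $I$ runs over all intervals. We claim that, for $s\in[1,2]$,
\beq\label{pairs}
\Phi_{v_2}(s)\lesssim\delta\sqrt N\Big(1+\sum_{r\in\mathcal R}M(r/s)\Big)^{1/2}.
\eeq

Indeed, take any $b$ and $X\leq N$. There are $W$ and $x$ with $|b(t-x)-W(t)|\leq\delta$ on $[x,x+2N]$. Each $j$ with $I_j\subset[x,x+sX]$ is admissible, because $b$ is close to a translate of an $(H,\delta)$-model on $I_j-x$. Put $\widetilde v(t)=v_2((t-x)/s)$ and $\psi_j(t)=(\widetilde v\one_{I_j})(t+y_j)$. Summing over these $j$, we have
\[
s\int_0^Xv_2(t)b(st)\,dt=\sum_j\int w_j(t)\psi_j(t)\,dt+O(\delta\sqrt N+\sqrt H).
\]
The terms in which $w_j$ is a given model $w$ contribute at most
\beq\label{cs}
\|w\|_2\Big(\sum_{j,j'}|\langle\psi_j,\psi_{j'}\rangle|\Big)^{1/2}.
\eeq
If $|y_{j'}-y_j|<H$, then $|j-j'|=O(1)$. As $\sum_j\|\psi_j\|_2^2\leq2$, these pairs add $O(1)$ to the sum in~\eqref{cs}. For the other pairs, we use $|\langle\psi_j,\psi_{j'}\rangle|\leq2M((y_{j'}-y_j)/s)$, a bound which \textbf{does not depend} on $x$ or $X$. There are $\lesssim\delta^{-1}$ models $w$, and $\|w\|_2\ll\sqrt H=\delta^2\sqrt N$. This proves~\eqref{pairs}.

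It remains to average $M$. Let $K=\lceil\delta^{-18}\rceil$, and divide $\R$ into intervals $J_1,\ldots,J_K$ with $\int_{J_i}|v_2|^2\leq1/K$. Setting $R_i(r)=\int_{J_i}v_2(t)\overline{v_2(t+r)}\,dt$, we have
\[
M(r)\leq2K^{-1/2}+\sum_{i\leq K}|R_i(r)|.
\]
By Plancherel's theorem, $\|R_i\|_2\leq K^{-1/2}\|\widehat{v_2}\|_\infty$. So, for $|r|\geq H$, \eqref{dil} and~\eqref{split} give
\[
\int_1^2M(r/s)\,ds\ll K^{-1/2}+K^{1/2}\delta^{20}(N/H)^{1/2}\ll\delta^9.
\]
Now~\eqref{pairs} and the Cauchy--Schwarz inequality yield $\int_1^2\Phi_{v_2}\lesssim\delta\sqrt N$.
\end{proof}

\subsection{Application to primes}
\begin{Prop}\label{p:primes}
Let $\cg$ be a uniformly Lipschitz family of small rank. Then, for a.e.\ $s>0$,
\[
\sup_{g\in\cg}\Big|\sum_{n\leq X}\Lambda(n)g(sn)-\int_0^Xg(st)\,dt\Big|=o(X)\quad\text{as }X\to\infty.
\]
\end{Prop}
\begin{proof}
The hypotheses survive a rescaling of time, so we may assume that $s\in[1,2]$. Let $N$ be a power of $2$, let $\ell=N^{3/4}$ and $\delta=N^{-1/1008}$, and put
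\[
v_N=\delta^{-1}\sum_{n<N}\Lambda(n)\one_{[n,n+\delta]}.
\]
Then $\|v_N\|_2\leq\delta^{-1/2}N^{1/2}\log N$. By Proposition~\ref{p:max}, the integrals $\int_1^2\Phi_{v_N}(s)N^{-1}\,ds$ are summable over powers of $2$. Hence $\Phi_{v_N}(s)=o(N)$ for a.e.\ $s$. Fix such an $s$.

Let $X\in[N/2,N)$ be an integer and $g\in\cg$. By the Lipschitz condition,
\[
\Big|\sum_{n\leq X}\Lambda(n)(g-A_\ell g)(sn)\Big|\leq\Phi_{v_N}(s)+O(\delta N)=o(X).
\]
On the other hand,
\[
\sum_{n\leq X}\Lambda(n)A_\ell g(sn)=\int_0^{sX+\ell}g(t)\Big(\frac1\ell\sum_{\substack{n\leq X\\ t-\ell\leq sn\leq t}}\Lambda(n)\Big)dt.
\]
The expression in brackets is always $O(\log N)$. By~\eqref{ingham}, it equals $1/s+o(1)$ for $N^{9/10}\leq t\leq sX$. So the right hand side is $\int_0^Xg(st)\,dt+o(X)$, uniformly in $g$.
\end{proof}

Given a flow and a function $f$, let $\cg_f$ be the family of the functions $t\mapsto f(\phi_tx)$. The space of continuous functions on a compact metric space is separable, and $\sum_{n\leq N}\Lambda(n)\ll N$. Thus we obtain the following.

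\begin{Cor}\label{c:crit}
If $\cg_f$ is uniformly Lipschitz and has small rank for a uniformly dense set of continuous $f$, then~\eqref{comp} holds for a.e.\ $s>0$ and every continuous $f$, uniformly in $x$.
\end{Cor}

\section{Proof of Theorem~\ref{t:flows}}
We check the assumption of Corollary~\ref{c:crit}.

(i) We may assume that the flow is vertical and that $f$ is $1$-Lipschitz. Cover the surface by finitely many closed rectangles with horizontal and vertical sides shorter than $1$, having singularities at most at their corners. Given $\delta$, mark all singularities, all corners, and $O(1/\delta)$ further points which cut the top sides into pieces of length at most $\delta$.

By a \emph{left leaf}, we mean a bi-infinite upward vertical path which, at each singularity it meets, leaves the angle $\pi$ on its left. A left leaf is determined by its outgoing direction at any one of its points. Hence there are $O(1/\delta)$ left leaves $\Gamma$ with $\Gamma(0)$ marked. As $(L,\delta)$-models, take the functions $t\mapsto f(\Gamma(t-L))$ on $[0,2L]$.

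Consider an orbit segment of length $L\geq1$, and slide it horizontally to the right until it first contains a marked point. Up to that moment it meets no singularity, so it sweeps out an immersed rectangle. The segment crosses the top side of one of our rectangles, so it slides by at most $\delta$. In its final position, it is a piece of a left leaf through a marked point. Therefore, $f$ along the segment is within $\delta$ of a piece of a model.

(ii) Let $\sigma$ be the substitution. Consider the continuous functions on the suspension which are Lipschitz along the flow and depend only on the height and on finitely many coordinates of the base point. They are dense, by the Stone--Weierstrass theorem. For such an $f$, the restriction of $t\mapsto f(\phi_tx)$ to an interval of length $L$ is a piece of a function determined by a word of length $O(L)$ of the subshift.

By the Perron--Frobenius theorem, the words $\sigma^j(a)$ have comparable lengths, growing geometrically with $j$. So there is $j$ such that all these lengths are $O(L)$ and each of the above words occurs in $\sigma^j(ab)$, for some two-letter word $ab$ of the subshift. These finitely many words provide $O(1)$ exact models. \qed

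\section{Proof of Theorem~\ref{t:mix} and some questions}
The example is a time change of a solenoid flow. The way in which it mixes is modelled on the time changes of linear flows due to Kochergin \cite{Ko} and Fayad \cite{Fa}.

\subsection{The flow}
Let $Z$ be the inverse limit of the circles $\R/k!\Z$, with points $z=(z_k)$ and Haar measure $dz$. The line $\R$ is a dense subgroup of $Z$, and it acts by translations $z\mapsto z+y$. Put
\[
\rho(z)=1+\sum_{k\geq6}\frac{2\pi k^{3/2}}{k!}\cos\frac{2\pi z_k}{k!}\in\Big[\frac12,\frac32\Big],\qquad G_k(z)=k^{3/2}\sin\frac{2\pi z_k}{k!}.
\]
Define the flow $(\phi_t)$ by $\phi_{\Theta(z,y)}z=z+y$, where
\beq\label{clock}
\Theta(z,y)=\int_0^y\rho(z+r)\,dr=y+\sum_{k\geq6}\big(G_k(z+y)-G_k(z)\big).
\eeq
Being a continuous time change of a minimal, uniquely ergodic flow, $(\phi_t)$ is minimal and uniquely ergodic. Its invariant measure is $\mu=\rho\,dz$.

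Below, $f$ and $g$ are trigonometric polynomials on $Z$. Such a function is Lipschitz along the flow and, for all large $k$, it depends only on $z_k$.

\begin{Lemma}\label{l:rank}
The family $\cg_f$ has small rank.
\end{Lemma}
\begin{proof}
Fix a small constant $c_f>0$. Given $L$ and $\delta$, take the least $k\geq6$ for which $f$ depends only on $z_k$ and $\sum_{i>k}i^{3/2}/i!\leq c_f\delta/L$. By the minimality of $k$,
\[
k!\ll_fk^{3/2}L/\delta\ll_f(L/\delta)\log^2(3L/\delta).
\]
If $z_k=z_k'$, then $|\Theta(z,y)-\Theta(z',y)|\ll c_f\delta$ for $0\leq y\leq2L$. Hence $|f(\phi_tz)-f(\phi_tz')|\leq\delta$ for $0\leq t\leq L$, if $c_f$ is small enough. Given $z$, we can find such a $z'$ of the form $\phi_{t_0}(0)$ with $0\leq t_0\leq2\,k!$. So the restrictions of $t\mapsto f(\phi_t(0))$ to the intervals $[jL,(j+2)L]$, $0\leq j\leq2\,k!/L$, serve as $(L,\delta)$-models.
\end{proof}

\subsection{Mixing}
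\begin{Lemma}\label{l:mix}
The flow $(\phi_t)$ is mixing with respect to $\mu$.
\end{Lemma}
\begin{proof}
It is enough to show that $\int f(\phi_Tz)g(z)\,dz\to0$ as $T\to\infty$, whenever $\int f\,d\mu=0$. Choose $k$ with $(k-1)!\leq2T<k!$, and put $q=(k-1)!$. For large $T$, both $f$ and $g$ are invariant under translation by $q$. Hence
\beq\label{avg}
\int f(\phi_Tz)g(z)\,dz=\int g(z)\,\frac1k\sum_{0\leq j<k}f(\phi_T(z+jq))\,dz.
\eeq
Set $R=2k^{3/2}\sin(\pi T/k!)$, so that $2k^{1/2}\leq R\leq2k^{3/2}$, and
\[
\omega(z)=\frac{2\pi(z_k+T/2)}{k!},\qquad t_j(z)=R\cos\Big(\omega(z)+\frac{2\pi j}k\Big)-R\cos\omega(z).
\]

Let $y$ solve $\Theta(z+jq,y)=T$. Then $0\leq y\leq k!$, and $y=T+O(k^{5/2})$ by~\eqref{clock}. We compute $\Theta(z+jq,y)-\Theta(z,y)$ term by term. The terms with index $i<k$ cancel, since $i!$ divides $q$. A term with $i>k$ is a second difference of $G_i$ with steps at most $k!$, so it is $O(i^{3/2}(k!/i!)^2)$. These terms sum to $O(k^{-1/2})$. The term $i=k$ equals $t_j(z)+o(1)$. Thus $\Theta(z,y)=T-t_j(z)+o(1)$ and, uniformly in $z$ and $j$,
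\[
f(\phi_T(z+jq))=f(z+y)=f(\phi_{T-t_j(z)}z)+o(1).
\]
In view of~\eqref{avg}, it remains to prove that $\frac1k\sum_jf(\phi_{T-t_j(z)}z)\to0$ in $L^2(\mu)$.

The measure $\mu$ is invariant, and $t_j(\phi_tz)=t_j(z)+o(1)$ for $0\leq t\leq k^2$. So it is enough to show that, uniformly in $z,z'\in Z$,
\beq\label{local}
\int_0^{k^2}\Big|\frac1k\sum_{0\leq j<k}f(\phi_{t-t_j(z)}z')\Big|^2dt=o(k^2).
\eeq
Let $F(t)=\chi(t)f(\phi_tz')$, where $\chi$ is the trapezoid equal to $1$ on $[-k^2,2k^2]$, with slopes $\pm1$. As $|t_j(z)|\leq k^2$ for large $k$, the left hand side of~\eqref{local} is at most
\[
\int_\R|\widehat F(\xi)|^2|S(\xi)|^2\,d\xi,\quad\text{where }S(\xi)=\frac1k\sum_{0\leq j<k}e\Big(\xi R\cos\Big(\omega(z)+\frac{2\pi j}k\Big)\Big).
\]

Fix a small $\alpha>0$. The range $|\xi|\geq1/\alpha$ contributes $O(\alpha^2k^2)$, since $\|F'\|_2^2\ll k^2$. By~\eqref{low}, the range $|\xi|\leq\alpha$ contributes
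\[
\ll k^2\sup_{x\in Z}\Big|2\alpha\int_0^{1/(2\alpha)}f(\phi_tx)\,dt\Big|^2+O_\alpha(1),
\]
and the supremum tends to zero with $\alpha$, by unique ergodicity. For $\alpha\leq|\xi|\leq1/\alpha$, discard the $O(\alpha k+1)$ values of $j$ at which the cosine in $S(\xi)$ has modulus less than $\alpha$. The others form $O(1)$ intervals, on which the second derivative of the phase has size $\asymp_\alpha R/k^2$. By~\eqref{vdc}, $|S(\xi)|\leq O(\alpha)+O_\alpha(k^{-1/4})$. We have $\|F\|_2^2\ll k^2$, so~\eqref{local} follows on letting $k\to\infty$ and then $\alpha\to0$.
\end{proof}

\noindent
{\em Proof of Theorem~\ref{t:mix}}: By Lemma~\ref{l:rank}, Corollary~\ref{c:crit} and the unique ergodicity of the flow, the homeomorphism $\phi_s$ satisfies a PNT for a.e.\ $s>0$. It is mixing by Lemma~\ref{l:mix}. If $\nu$ is a $\phi_s$-invariant probability measure, then $\frac1s\int_0^s(\phi_t)_*\nu\,dt=\mu$. Since $\mu$ is ergodic for $\phi_s$, this forces $\nu=\mu$. As $\mu$ has full support, $\phi_s$ is also minimal. \qed

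\subsection{Questions}
Our arguments need a parameter to average over. In particular, they do not give a PNT for the subshift of one given primitive substitution of non-constant length, a problem raised in \cite{Dr-Mu-Sp} in the setting of morphic sequences. For such a subshift $(X,S)$, Theorem~\ref{t:flows} with roof function~$1$ gives only the equidistribution of $(S^{\lfloor sp\rfloor}x)_p$ for a.e.\ $s>0$ and all $x\in X$. Similarly, we do not know whether one can take $s=1$ for a.e.\ direction on a given translation surface.

The constant $c$ in Theorem~\ref{t:main} is very small, so Corollary~\ref{c:main} is far from covering the set of squares. Is $(T_\la^{n^2}x)$ equidistributed for a.e.\ $\la$ and every $x$?

\end{document}
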